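\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,margin=2.0cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\HS}{\mathrm{HS}}
\allowdisplaybreaks[4]

\title{The Peierls Gap of One-Dimensional Fermionic Ground States\\ at Arbitrary Coupling and Filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider orthonormal ground states of the nonlinear Schr\"odinger system
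\[
-u_i''-\Big(\sum_{k=1}^Nu_k^2\Big)^{p-1}u_i=\mu_iu_i\quad\mbox{in }\ \R,\ \ i=1,\cdots,N.\eqno{(S)}
\]
For every $1<p<2$, we prove that the occupied levels of any ground state are separated from the rest of the spectrum by a gap which does not depend on $N$. This is a case of a general theorem confirming Peierls' prediction that a one-dimensional ground state is never a metal. It applies to real quasi-one-dimensional Hamiltonians with an attractive local nonlinearity, and assumes no periodicity, smallness or particular filling. For the static Holstein model with coupling $0<g\le1$, it gives a gap of at least $e^{-C/g}$ at every filling and in every volume, which is optimal up to the value of $C$. As an application, we show for all $1<p<2$ that ground states of $(S)$ are chains of uniformly exponentially localized orbitals, that their energy is $Ne(p)+O(1)$, and that their density oscillates on every interval of a fixed length. This excludes the fluid alternative in the large-$N$ problem of [Gontier--Lewin--Nazar, ARMA, 2021]. Periodicity of the limiting density is not proved here.
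\end{abstract}

\tableofcontents

\section{Introduction and main results}

This paper is concerned with the fermionic nonlinear Schr\"odinger system
\begin{equation}\label{sys}
-u_i''-\rho^{p-1}u_i=\mu_iu_i\ \ \hbox{in}\ \ \R,\qquad \rho:=\sum_{j=1}^Nu_j^2,\qquad i=1,\cdots,N,
\end{equation}
where $\mu_1\le\cdots\le\mu_N$ and $U=(u_1,\cdots,u_N)$ is orthonormal in $L^2(\R)$. It describes $N$ fermions which are bound by a potential that they create themselves. Such a potential may be a local exchange term, as in Kohn--Sham theory, or the static deformation of a chain of atoms. Ground states of \eqref{sys} are the minimizers of
\begin{equation}\label{JN}
J_N(p):=\inf\Big\{E_p(U):\ U\in H^1(\R;\R^N),\ \langle u_i,u_j\rangle=\delta_{ij}\Big\},\qquad
E_p(U):=\int_\R\Big(|U'|^2-\frac1p\rho^p\Big)dx.
\end{equation}

Gontier, Lewin and Nazar \cite[Theorems 3 and 4]{GLN} proved that $J_N(p)$ is attained for all $N$ if $1<p<1.614$, and for infinitely many $N$ if $1<p<2$. At $p=2$ there is no minimizer with $N\ge2$ \cite{FGL}. Chen, Guo, Luo and Wei \cite{CGLW2,CGLW} classified the solutions of the cubic system. They deduced that, for each fixed $N\ge2$, minimizers exist just below $p=2$, where they consist of $N$ distant solitons, and do not exist just above. For $2\le p<3$, the identity $J_N(p)=NJ_1(p)$ follows from the one-dimensional Lieb--Thirring conjecture (see \cite{FGL}), which has recently been proved \cite{RS,OAI}. Binding is thus a feature of the range $1<p<2$, and the basic question there is what a ground state looks like when $N$ is large. Two scenarios are put forward in \cite{GLN}: the density could converge to a constant (a fluid) or to a nontrivial periodic function (a crystal, cf.\ \cite{BL}). The second one is conjectured there for all $1<p<2$. The expansions of \cite{CGLW} do not reach this question, because they require $p$ to be close to $2$ in terms of $N$.

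Behind this conjecture is a classical prediction of Peierls \cite{Pei} and Fr\"ohlich \cite{Fro}. A one-dimensional metal coupled to a classical field should distort and open a gap at the Fermi level, whatever the filling and the coupling. The textbook argument shows that the undistorted chain is unstable. It says nothing about the true minimizer, which is not known to be periodic or close to the undistorted chain. Rigorous results have relied on special circumstances. At half filling, particle--hole symmetry leads to exact dimerization for the bond model \cite{KL,LN} and for the Holstein model \cite{LM}. Certain integrable models are solved by finite-gap potentials \cite{Bel,BDK}. At large coupling, insulating states are obtained by continuation from decoupled sites \cite{AAR}. At small coupling and rational filling, distorted stationary points are constructed in \cite{BGM}, and are shown to be local minima among fields of a given period. We know of no result on the gap of global minimizers at general filling and coupling. {\em Our first goal is to prove Peierls' prediction in this generality, for continuous and discrete systems alike.}

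Once the gap is known, the ground states of \eqref{sys} can be analyzed locally, with constants independent of $N$. {\em Our second goal is to use this to describe the minimizers of $J_N(p)$ in the whole range $1<p<2$, uniformly in the particle number.}

\subsection{Main results}

After an orthogonal change of basis, a minimizer $U$ of $J_N(p)$ solves \eqref{sys}. We write $H=-\partial_x^2-\rho^{p-1}$, and let $\mu_{N+1}$ be the bottom of the spectrum of $H$ on the orthogonal complement of $u_1,\cdots,u_N$.

\begin{theorem}\label{thm:nls}
For every $1<p<2$ there exists $\Delta=\Delta(p)>0$ such that, for all $N\ge1$, every minimizer of $J_N(p)$ satisfies
\[
\mu_{N+1}-\mu_N\ge\Delta .
\]
\end{theorem}

For a fixed $N$, the inequality $\mu_N<\mu_{N+1}$ is a familiar ``no unfilled shell'' property \cite{BLLS,FGL2}. The content of Theorem~\ref{thm:nls} is the uniformity: in a fluid, the gap would be of order $1/N$. Proposition~\ref{prop:tube} gives the same conclusion in tubes of $\R^d$ with a bounded external potential. This includes the Dirac exchange $p=4/3$ in a three-dimensional wire.

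We next turn to the static Holstein model \cite{Hol}, which is the lattice version of \eqref{JN} with $p=2$. For $1\le\Lambda<\infty$ let $\T=\R/\Lambda\Z$, and for $\Lambda=\infty$ let $\T=\R$. Consider a finite set $\Omega$, a position map $X:\Omega\to\T$ and a real symmetric matrix $T=(t_{xy})$ such that, for some $K\ge1$ and all intervals $I\subset\T$ of length $|I|\ge1$,
\begin{equation}\label{hop}
\#X^{-1}(I)\le K|I|,\qquad
\max_{x\in\Omega}\sum_{y\in\Omega}|t_{xy}|\big(1+\operatorname{dist}(X(x),X(y))\big)^2\le K .
\end{equation}
Chains, rings, ladders and tubes are of this form, with or without disorder. For $g>0$ and $1\le N<\#\Omega$, the energy of a field $V:\Omega\to\R$ is
\begin{equation}\label{holstein}
\mathcal H(V):=\sum_{j=1}^N\lambda_j(T-V)+\frac1{4g}\sum_{x\in\Omega}V_x^2,
\end{equation}
where $\lambda_1\le\lambda_2\le\cdots$ are the eigenvalues.

\begin{theorem}\label{thm:holstein}
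Assume \eqref{hop} and set $g_*=\min\{g,1\}$. There exists $C>0$, depending only on $K$, such that every minimizer $V$ of \eqref{holstein} has the following properties.
\begin{enumerate}
\item[(i).] $\lambda_{N+1}(T-V)-\lambda_N(T-V)\ge e^{-C/g_*}$.
\item[(ii).] Suppose that $\Omega=(\Z/\Lambda\Z)\times S$, that $X$ is the first coordinate, and that $\Lambda\ge e^{C/g_*}$. If $T-V$ commutes with the translation by a divisor $r$ of $\Lambda$, then $Nr/\Lambda$ is an integer.
\end{enumerate}
\end{theorem}

Thus on a long homogeneous ring whose filling $N/\Lambda$ has denominator $q$ in lowest terms, the period of every ground state is a multiple of $q$, at every coupling.

\begin{remark}
The dependence on $g$ in (i) is optimal up to the value of $C$. On the half-filled nearest-neighbor ring, the ground states are $V_x=g\pm(-1)^x\phi$ by \cite{LM}. In the infinite volume limit, $\phi$ solves $\int_{-\pi/2}^{\pi/2}(4\cos^2k+\phi^2)^{-1/2}dk=\pi/g$. The gap is therefore $2\phi=(16+o(1))e^{-\pi/g}$ as $g\to0$.
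\end{remark}

Both theorems come from one general statement. Let $(\Omega,dx)$ be a $\sigma$-finite measure space and let $X:\Omega\to\T$ be measurable. Let $H$ be a self-adjoint operator on $L^2(\Omega)$. Let $P\ne0,1$ be an orthogonal projection which commutes with $H$, such that $H$ is bounded on $\Ran P$. The rank of $P$ may be infinite. Put
\[
E_-:=\sup\sigma\big(H|_{\Ran P}\big),\qquad E_+:=\inf\sigma\big(H|_{\ker P}\big),\qquad
\Phi(t):=\frac{t^2}{1+|t|}.
\]
The density of a finite-rank operator $Z=\sum_i|a_i\rangle\langle b_i|$ is $\rho_Z:=\sum_ia_i\overline{b_i}$. We call an operator real if it commutes with complex conjugation. Our assumptions involve two constants $K\ge1$ and $0<g\le1$.
\begin{enumerate}
\item[(H1).] The measure of $X^{-1}(I)$ is at most $K|I|$ for every interval $I\subset\T$ with $|I|\ge1$.
\item[(H2).] $H$ and $P$ are real.
\item[(H3).] There is a symmetric operator $B$ on $\Dom(H)$, with $iB$ real, such that for all $\varphi\in\Dom(H)$ and $f\in C_b^\infty(\T)$ we have $f(X)\varphi\in\Dom(H)$ and
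\[
\|B\varphi\|\le K\big(\|\varphi\|+\|(H-E_-)\varphi\|\big),\qquad
\big\|[H,f(X)]\varphi+if'(X)B\varphi\big\|\le K\|f''\|_\infty\|\varphi\| .
\]
\item[(H4).] If $S$ is a real antisymmetric operator of finite rank with range in $\Dom(H)$, and $Q=e^SPe^{-S}$, then
\[
\Tr H(Q-P)\ge g\int_\Omega\Phi(\rho_{Q-P})\,dx .
\]
\end{enumerate}
Here (H1) says that the system is quasi-one-dimensional, and (H2) is time-reversal symmetry. The operator $B$ in (H3) is the velocity $i[H,X]$. Finally, (H4) expresses that $P$ minimizes an energy which is strictly concave in the density and whose mean-field operator is $H$.

\begin{theorem}\label{thm:general}
Under \emph{(H1)--(H4)} we have $E_+-E_-\ge e^{-C/g}$, where $C>0$ depends only on $K$.
\end{theorem}

Let us explain the proof. Since nothing is known about the potential, there are no Bloch waves and no Fermi momentum to perturb around. We use instead the Fermi velocity at energy resolution $\eps$,
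\[
w(\eps):=\|\Pi_\eps B\Pi_\eps\|,\qquad \Pi_\eps:=\one_{[-\eps,\eps]}(H-\mu),
\]
where $\mu$ is a suitable Fermi level. This is a monotone function of $\eps$. Such compressed commutators are the basic object of Mourre theory \cite{Mou}. We exclude both small and large values of $w$.

If $w(\eps)\ll g$ and the gap is much smaller than $\eps$, there are slow wave packets at the Fermi level. These trap themselves, like Holstein's polaron \cite{Hol}, which contradicts minimality. If $w$ is positive and almost constant over many scales, we pick a state $\psi$ of almost maximal velocity. Maximality forces $e^{\pm ikX}\psi$ to have energy close to $\mu\pm wk$. By time reversal, $\overline{e^{ikX}\psi}$ is an empty state, while $e^{-ikX}\psi$ is occupied. The transition density of this pair is $\psi^2$, which does not depend on $k$. Hence the single potential $\overline\psi{}^2/|\psi|^2$ couples such pairs on all scales at once. Its response contains Peierls' logarithm, and minimality bounds the number of scales by $Cw/g$, up to a lower order term.

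Our last result applies Theorem~\ref{thm:nls} to the large-$N$ problem. Recall from \cite{GLN} that the energy per particle $e(p):=\lim_{N\to\infty}J_N(p)/N=\inf_NJ_N(p)/N$ is finite.

\begin{theorem}\label{thm:structure}
Let $1<p<2$. There exist $c,C>0$, depending only on $p$, such that
\begin{equation}\label{surface}
c\le J_N(p)-Ne(p)\le C\quad\hbox{for all }N\ge1,
\end{equation}
and such that every minimizer $U$ of $J_N(p)$ has the following properties.
\begin{enumerate}
\item[(i).] The span of $u_1,\cdots,u_N$ has an orthonormal basis $\phi_1,\cdots,\phi_N$ with $|\phi_j(x)|\le Ce^{-c|x-z_j|}$ for some points $z_1\le\cdots\le z_N$.
\item[(ii).] An interval of length one contains at most $C$ of the $z_j$. Moreover, $z_{j+1}-z_j\le C$ for all but at most $C$ indices $j$.
\item[(iii).] On every interval $I$ of length $C$ we have $\max_I\rho\ge(1+c)\min_I\rho$. Each $z_j$ is within distance $C$ of a local maximum of $\rho$, and $\rho$ has at least $cN$ local maxima.
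\item[(iv).] Along any sequence of minimizers with $N\to\infty$, the translated densities $\rho(\cdot+y_N)$ are precompact for locally uniform convergence. A limit $\rho_\infty$ is either identically zero, or positive and nonconstant. The operator $-\partial_x^2-\rho_\infty^{p-1}$ has no spectrum in $(\mu_\infty,\mu_\infty+\Delta)$, where $\mu_\infty$ is a limit point of $\mu_N$ along the same subsequence. For suitable $y_N$ we have $c\le\rho_\infty\le C$ on all of $\R$.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem~\ref{thm:structure} rules out the fluid scenario of \cite{GLN} for every $1<p<2$, and produces infinitely extended insulating limits which break translation invariance. It does not show that these limits are periodic, so that part of the conjecture is not settled here. We also note that (H4) concerns a coupling to the density. The bond model of \cite{KL} is not covered.
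\end{remark}

The remaining sections are arranged as follows. Section~\ref{sec:min} extracts two inequalities from (H4), and Section~\ref{sec:packets} studies wave packets near the Fermi level. They are combined in Section~\ref{sec:velocity} to prove Theorem~\ref{thm:general}. Theorems~\ref{thm:nls} and \ref{thm:holstein} are derived in Section~\ref{sec:appl}, and Theorem~\ref{thm:structure} in Section~\ref{sec:structure}. Two auxiliary estimates are left to Appendix~\ref{app}.

\section{Two consequences of minimality}\label{sec:min}

Throughout Sections~\ref{sec:min}--\ref{sec:velocity} we assume (H1)--(H4), and $c,C$ denote positive constants depending only on $K$. In this section we test (H4) first with a finite rotation of one orbital, and then with an infinitesimal rotation of many orbitals.

\subsection{Self-trapping and the Fermi level}

The first lemma selects a Fermi level $\mu$. It shows that a function localized on a length $\ell$ cannot have its energy much closer to $\mu$ than $g/\ell$.

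\begin{lemma}\label{lem:polaron}
There exists $\mu$ with $E_-\le\mu\le\min\{E_+,E_-+\frac12\}$ such that, with
\[
A:=H-\mu,\qquad \Pi_\eps:=\one_{[-\eps,\eps]}(A),\qquad c_1:=(73K)^{-1},
\]
the following holds. If $\ell\ge1$ and $\varphi\in L^2(\Omega)$ vanishes outside $X^{-1}(I)$ for an interval $I$ with $|I|\le\ell$, then
\begin{equation}\label{polaron}
\|\Pi_{c_1g/\ell}\,\varphi\|^2\le\tfrac12\|\varphi\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $u\in\Ran P$ and $v\in\ker P\cap\Dom(H)$ be real and normalized. The choices $S=\pm\frac\pi4(|v\rangle\langle u|-|u\rangle\langle v|)$ replace $u$ by $(u\pm v)/\sqrt2$. The corresponding projections $Q_\pm$ satisfy
\[
\Tr H(Q_\pm-P)=\tfrac12\big(\langle v,Hv\rangle-\langle u,Hu\rangle\big),\qquad
\rho_\pm:=\rho_{Q_\pm-P}=\tfrac12(v^2-u^2)\pm uv .
\]
Since $\rho_+^2+\rho_-^2=\frac12(u^2+v^2)^2$, we have $\max|\rho_\pm|\ge\frac12(u^2+v^2)$ pointwise. The function $\Phi$ is even and convex with $\Phi(0)=0$, hence increasing and superadditive on $[0,\infty)$. Adding the two instances of (H4) gives
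\[
\langle v,Hv\rangle-g\int\Phi(v^2/2)\ \ge\ \langle u,Hu\rangle+g\int\Phi(u^2/2).
\]
Let $\mu$ be the supremum of the right-hand side over $u$. The stated bounds on $\mu$ follow from (H2) and $0\le\Phi(t)\le|t|$. For all $u,v$ as above,
\begin{equation}\label{decoupled}
-\langle u,Au\rangle\ge g\int\Phi(u^2/2),\qquad \langle v,Av\rangle\ge g\int\Phi(v^2/2).
\end{equation}

As $\Pi_\eps$ is real, it is enough to prove \eqref{polaron} for real normalized $\varphi$. Let $\eps=c_1g/\ell$ and $\Sigma=X^{-1}(I)$, so that $|\Sigma|\le K\ell$. Suppose that $\|P\Pi_\eps\varphi\|\ge\frac12$, and put $u=P\Pi_\eps\varphi/\|P\Pi_\eps\varphi\|$. Then $\langle u,\varphi\rangle\ge\frac12$, and therefore $\int_\Sigma u^2\ge\frac14$. By \eqref{decoupled} and Jensen's inequality,
\[
\eps\ge-\langle u,Au\rangle\ge g|\Sigma|\,\Phi\Big(\frac1{8|\Sigma|}\Big)=\frac g{64|\Sigma|+8}\ge\frac g{72K\ell},
\]
which is false. Thus $\|P\Pi_\eps\varphi\|<\frac12$. In the same way $\|(1-P)\Pi_\eps\varphi\|<\frac12$, and \eqref{polaron} follows.
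\end{proof}

We keep this $\mu$ from now on. Then $A\le0$ on $\Ran P$ and $A\ge0$ on $\ker P$, and (H3) yields
\begin{equation}\label{Bbound}
\|B\varphi\|\le2K\|\varphi\|+K\|A\varphi\| .
\end{equation}
When $\T$ is a circle, \eqref{polaron} with $\ell=\Lambda$ applies to every $\varphi$. Hence, in all cases,
\begin{equation}\label{ring}
\Pi_\delta\ne0\quad\Longrightarrow\quad\Lambda>c_1g/\delta .
\end{equation}

\subsection{A bound on the linear response}

\begin{lemma}\label{lem:response}
Let $E_1,\cdots,E_n>0$ be such that the intervals $[E_j/2,3E_j/2]$ are disjoint, and set $P_j^\pm:=\one_{[E_j/2,3E_j/2]}(\pm A)$. Then for every complex-valued $W\in L^2(\Omega)\cap L^\infty(\Omega)$,
\begin{equation}\label{response}
\sum_{j=1}^n\frac1{E_j}\big\|P_j^+WP_j^-\big\|_\HS^2\le\frac3{4g}\int_\Omega|W|^2dx .
\end{equation}
\end{lemma}

\begin{proof}
Let $Z=(1-P)ZP$ be a real operator of finite rank with range in $\Dom(H)$, and take $S=t(Z-Z^*)$ in (H4). Within a fixed finite-dimensional subspace of $\Dom(H)$ we have
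\[
Q-P=t(Z+Z^*)+t^2(ZZ^*-Z^*Z)+O(t^3).
\]
Also $\Tr(Q-P)=0$, so $H$ may be replaced by $A$. Dividing by $t^2$ and using Fatou's lemma, we get
\begin{equation}\label{second}
\mathcal E(Z):=\Tr(Z^*AZ)-\Tr(ZAZ^*)\ge4g\int_\Omega|\rho_Z|^2dx .
\end{equation}
If $Z=Z_1+iZ_2$ with $Z_1,Z_2$ real, both sides split into the contributions of $Z_1$ and $Z_2$. Thus \eqref{second} also holds for complex $Z$.

Note that $P_j^-\le P$ and $P_j^+\le1-P$. Choose projections $R_j\le P_j^-$ of finite rank, and put
\[
Y_j=P_j^+WR_j,\qquad Z=\sum_jE_j^{-1}Y_j,\qquad s=\sum_jE_j^{-1}\|Y_j\|_\HS^2 .
\]
The spectral windows are disjoint, so $\mathcal E(Z)=\sum_jE_j^{-2}\mathcal E(Y_j)\le3s$. On the other hand, $\int\overline W\rho_Z=\Tr(\overline WZ)=s$. The Cauchy--Schwarz inequality and \eqref{second} give $s^2\le\|W\|_2^2\cdot3s/(4g)$. Taking the supremum over the $R_j$ proves \eqref{response}.
\end{proof}

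\section{Wave packets near the Fermi level}\label{sec:packets}

Here we show that an approximate eigenvector of the compressed velocity behaves like a plane wave with linear dispersion. In this section we fix
\begin{equation}\label{data}
0<\delta\le\eps\le1,\qquad \psi\in\Ran\Pi_\delta,\quad\|\psi\|=1,\qquad 0\le w\le3K,\qquad \beta:=\|\Pi_\eps B\psi-w\psi\| .
\end{equation}
The part of $B\psi$ with energy far from $\mu$ will be absorbed by the corrector $\xi:=A^{-1}(1-\Pi_\eps)B\psi$. By \eqref{Bbound},
\begin{equation}\label{corrector}
B\psi=\Pi_\eps B\psi+A\xi,\qquad \|B\psi\|\le3K,\qquad \|\xi\|+\|B\xi\|\le C/\eps .
\end{equation}

\subsection{Spectral localization}

Fix an even real function $\zeta\in C_c^\infty((-\frac12,\frac12))$ with $\int\zeta^2=1$, and let $\zeta_\ell=\ell^{-1/2}\zeta(\cdot/\ell)$. For $1\le\ell\le\Lambda$ and $q\in\R$, we regard $f_{\ell,q}(x)=\zeta_\ell(x)e^{iqx}$ as a function on $\T$ supported near $0$. Define
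\[
\psi_a^{\ell,q}:=f_{\ell,q}(X-a)\,\psi\quad(a\in\T),\qquad\hbox{so that}\qquad\int_\T\|\psi_a^{\ell,q}\|^2da=1 .
\]

\begin{lemma}\label{lem:packet}
Let $\kappa=|q|+1/\ell$. For every $\sigma>0$,
\begin{equation}\label{packet}
\Big(\int_\T\big\|\one_{\{|A-wq|>\sigma\}}\psi_a^{\ell,q}\big\|^2da\Big)^{1/2}
\le\frac{C\kappa}\eps+\frac C\sigma\Big(\delta+\beta\kappa+\frac{\kappa^2}\eps+\frac w\ell\Big).
\end{equation}
\end{lemma}

\begin{proof}
Write $F=\one_{\{|A-wq|>\sigma\}}$. Let $k\in\R$ if $\Lambda=\infty$, and $k\in2\pi\Lambda^{-1}\Z$ otherwise. We claim that
\begin{equation}\label{boost}
\|Fe^{ikX}\psi\|\le\frac{C|k|}\eps+\frac C\sigma\Big(\delta+\beta|k|+\frac{k^2}\eps+w|k-q|\Big).
\end{equation}
This is trivial if $|k|>\eps$. Otherwise put $\varphi=\psi-k\xi$, so that $\|\varphi\|\le C$. By (H3),
\[
\big\|Ae^{ikX}\varphi-e^{ikX}(A+kB)\varphi\big\|\le Ck^2,
\]
and by \eqref{corrector},
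\[
(A+kB-wk)\varphi=A\psi+k(\Pi_\eps B\psi-w\psi)-k^2(B\xi-w\xi).
\]
It follows that
\[
\sigma\|Fe^{ikX}\varphi\|\le\|(A-wq)e^{ikX}\varphi\|\le\delta+\beta|k|+Ck^2/\eps+Cw|k-q| .
\]
Since $\|\varphi-\psi\|\le C|k|/\eps$, this proves \eqref{boost}.

Now expand $f=f_{\ell,q}$ in plane waves. By Plancherel's theorem in the variable $a$, the square of the left-hand side of \eqref{packet} equals $\int\|Fe^{ikX}\psi\|^2d\nu(k)$. Here $\nu$ is the probability measure proportional to $|\widehat f(k)|^2$. Its moments are
\[
\int k^2d\nu=\|f'\|_2^2\le C\kappa^2,\quad \int k^4d\nu=\|f''\|_2^2\le C\kappa^4,\quad \int(k-q)^2d\nu=\|f'-iqf\|_2^2\le C\ell^{-2}.
\]
Taking the $L^2(\nu)$ norm in \eqref{boost} gives \eqref{packet}.
\end{proof}

\subsection{Conservation of the current}

The next estimate says that a state with a definite nonzero velocity is evenly spread along $\T$.

\begin{lemma}\label{lem:flux}
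For every real $f\in C_b^\infty(\T)$,
\[
w\Big|\int_\Omega f'(X)|\psi|^2dx\Big|\le2\delta\|f\|_\infty+C\Big(\beta+\frac\delta\eps\Big)\|f'\|_\infty+\frac C\eps\big(\|f''\|_\infty+\|f'''\|_\infty\big).
\]
\end{lemma}

\begin{proof}
Since $\|A\psi\|\le\delta$, we have $|\langle\psi,[A,f(X)]\psi\rangle|\le2\delta\|f\|_\infty$. Then (H3) gives
\[
|\langle f'(X)\psi,B\psi\rangle|\le2\delta\|f\|_\infty+K\|f''\|_\infty .
\]
Insert $B\psi=w\psi+(\Pi_\eps B\psi-w\psi)+A\xi$. The second term contributes at most $\beta\|f'\|_\infty$. The third contributes at most $\|Af'(X)\psi\|\,\|\xi\|$, and (H3) applied to $f'$ shows that
\[
\|Af'(X)\psi\|\le\delta\|f'\|_\infty+3K\|f''\|_\infty+K\|f'''\|_\infty .
\]
We conclude by \eqref{corrector}.
\end{proof}

\section{The Fermi velocity and the spectral gap}\label{sec:velocity}

This section contains the proof of Theorem~\ref{thm:general}. We study the function
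\[
w(\eps):=\|\Pi_\eps B\Pi_\eps\|,\qquad0<\eps\le1 .
\]
It is nondecreasing, and $w(\eps)\le3K$ by \eqref{Bbound}. We fix $\delta>0$ with $\Pi_\delta\ne0$. Our task is to bound $\delta$ from below.

\subsection{A small gap forces ballistic motion}

\begin{proposition}\label{prop:ballistic}
There exist $c_2>0$ and $C_2\ge1$, depending only on $K$, such that $w(\eps)\ge c_2g$ whenever $C_2\delta/g^2\le\eps\le1$.
\end{proposition}

\begin{proof}
Take a normalized $\psi\in\Ran\Pi_\delta$ and use \eqref{data} with $w=0$, so that $\beta\le w(\eps)$. Let $M\ge1$, and set
\[
\ell=\frac M{g\eps},\qquad q=0,\qquad \sigma=\frac{c_1g}\ell .
\]
If $C_2\ge M/c_1$, then $1\le\ell\le\Lambda$ by \eqref{ring}. Lemma~\ref{lem:polaron} applies to each $\psi_a^{\ell,0}$, so the left-hand side of \eqref{packet} is at least $1/\sqrt2$. Hence
\[
\frac1{\sqrt2}\le C\Big(\frac1{\ell\eps}+\frac{\delta\ell}g+\frac{w(\eps)}g+\frac1{g\ell\eps}\Big)\le C\Big(\frac2M+\frac M{C_2}+\frac{w(\eps)}g\Big).
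\]
It remains to choose first $M$ and then $C_2$ large.
\end{proof}

\subsection{Ballistic motion is unstable}

\begin{proposition}\label{prop:peierls}
There exists $\eta\in(0,1)$, depending only on $K$, with the following property. If $C_2\delta/g^2\le\eps'\le\eps\le1$ and $w(\eps)\le(1+\eta)w(\eps')$, then
\begin{equation}\label{plateau}
\log\frac\eps{\eps'}\le C\,\frac{w(\eps')}g+C\log\frac2g .
\end{equation}
\end{proposition}

\begin{proof}
Write $w=w(\eps')$, so that $c_2g\le w\le3K$. The constants $C$ in Steps 1--3 do not depend on $\eta$.

\medskip\noindent\textbf{Step 1. The fastest state.}
Complex conjugation preserves $\Ran\Pi_{\eps'}$ and changes the sign of $\langle\psi,B\psi\rangle$. We can therefore choose a normalized $\psi\in\Ran\Pi_{\eps'}$ with $\langle\psi,B\psi\rangle\ge(1-\eta)w$. Since $\|\Pi_\eps B\psi\|\le w(\eps)\le(1+\eta)w$,
\[
\beta^2=\|\Pi_\eps B\psi-w\psi\|^2\le\big[(1+\eta)^2-2(1-\eta)+1\big]w^2\le5\eta w^2 .
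\]
We shall apply Section~\ref{sec:packets} to this $\psi$, with $\eps'$ in the role of $\delta$.

Put $L=\eta w/\eps'$ and $\ell_j=4^{-j}L$. Let $n\ge0$ be the number of integers $j\ge1$ with $\ell_j\ge(\eta^2w\eps)^{-1}$. Then
\begin{equation}\label{nscales}
4^{n+1}>\eta^3w^2\,\eps/\eps' .
\end{equation}
If $\eta$ is small, then $\ell_j\ge1$ for $1\le j\le n$, and $4L\le\Lambda$ by \eqref{ring}. For $1\le j\le n$ define
\[
q_j=\frac1{\eta\ell_j},\qquad E_j=wq_j,\qquad
u_{j,a}=\psi_a^{\ell_j,-q_j},\qquad v_{j,a}=\overline{\psi_a^{\ell_j,q_j}} .
\]
As $E_{j+1}=4E_j$, the windows of Lemma~\ref{lem:response} are disjoint. Let $P_j^\pm$ be as in that lemma, and let
\[
m_j(a):=\|u_{j,a}\|^2=\|v_{j,a}\|^2=\int_\Omega\zeta_{\ell_j}^2(X-a)|\psi|^2dx .
\]
We use Lemma~\ref{lem:packet} with $q=\pm q_j$ and $\sigma=E_j/2$. The right-hand side of \eqref{packet} is at most
\[
C\Big(\frac{q_j}\eps+\frac{\eps'}{wq_j}+\frac\beta w+\frac{q_j}{w\eps}+\frac1{q_j\ell_j}\Big)\le C\sqrt\eta,
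\]
because $q_j/(w\eps)\le\eta$, $\eps'/(wq_j)\le\eta^2$ and $q_j\ell_j=1/\eta$. The projection $P_j^+$ is real, so
\[
\int_\T r_j(a)\,da\le C\eta,\qquad r_j(a):=\|(1-P_j^-)u_{j,a}\|^2+\|(1-P_j^+)v_{j,a}\|^2 .
\]
Consequently the set $G_j:=\{a\in\T:\ m_j(a)>0,\ r_j(a)\le m_j(a)/16\}$ satisfies
\begin{equation}\label{good}
\int_{G_j}m_j(a)\,da\ge1-C\eta .
\end{equation}

\medskip\noindent\textbf{Step 2. One potential for all scales.}
For $b\in\T$ define
\[
W_b:=\one_{\{\operatorname{dist}(X,b)\le2L\}}\,\frac{\overline\psi{}^2}{|\psi|^2},\qquad
G_{j,b}:=\{a\in G_j:\ \operatorname{dist}(a,b)\le L+\ell_j/2\},
\]
with $W_b=0$ where $\psi=0$. We may assume $n\ge1$ in this step and the next. Then $|W_b|\le1$, and $\|W_b\|_2^2\le4KL$ by (H1). For $a\in G_{j,b}$ the two oscillating factors cancel:
\[
\langle v_{j,a},W_bu_{j,a}\rangle=\int_\Omega\zeta_{\ell_j}^2(X-a)\,\psi^2\,W_b\,dx=m_j(a).
\]
By the definition of $G_j$, inserting $P_j^+$ or $P_j^-$ changes this matrix element by at most $m_j(a)/4$ each. Thus $|\langle v_{j,a},P_j^+W_bP_j^-u_{j,a}\rangle|\ge m_j(a)/2$, and
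\[
\|P_j^+W_bP_j^-u_{j,a}\|\ge\tfrac12\|u_{j,a}\| .
\]
A maximal $\ell_j$-separated subset of $G_{j,b}$ has at least $|G_{j,b}|/(2\ell_j)$ points. The corresponding $u_{j,a}$ have disjoint supports, so they are orthogonal. This gives
\[
\frac1{E_j}\|P_j^+W_bP_j^-\|_\HS^2\ge\frac{\eta\ell_j}w\cdot\frac{|G_{j,b}|}{8\ell_j}=\frac{\eta\,|G_{j,b}|}{8w}.
\]
Lemma~\ref{lem:response} now implies
\begin{equation}\label{upper}
\sum_{j=1}^n\frac{|G_{j,b}|}{2L}\le\frac{12Kw}{\eta g}\qquad\hbox{for every }b\in\T .
\end{equation}

\medskip\noindent\textbf{Step 3. The sets $G_j$ have large density.}
Let $\theta_j=\one_{G_j}*\zeta_{\ell_j}^2$, and let $\widetilde\theta_j(b)$ be the mean of $\theta_j$ over $[b-L,b+L]$. Then $0\le\theta_j\le1$ and, by \eqref{good},
\begin{equation}\label{theta}
\int_\Omega\theta_j(X)|\psi|^2dx\ge1-C\eta,\qquad \widetilde\theta_j(b)\le\frac{|G_{j,b}|}{2L}.
\end{equation}
The function
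\[
f(x)=\frac1{2L}\int_{-L}^L\int_0^t\theta_j(x+y)\,dy\,dt
\]
belongs to $C_b^\infty(\T)$ and satisfies
\[
f'=\widetilde\theta_j-\theta_j,\qquad\|f\|_\infty\le L,\qquad\|f'\|_\infty\le1,\qquad\|f''\|_\infty+\|f'''\|_\infty\le C/\ell_j .
\]
We have $\eps'L=\eta w$, $(w\eps\ell_j)^{-1}\le\eta^2$ and $\eps'/(w\eps)=\eta/(L\eps)\le\eta^3w$. Lemma~\ref{lem:flux} therefore gives
\[
\Big|\int_\Omega(\widetilde\theta_j-\theta_j)(X)|\psi|^2dx\Big|\le\frac Cw\Big(\eps'L+\beta+\frac{\eps'}\eps+\frac1{\eps\ell_j}\Big)\le C\sqrt\eta .
\]
We now fix $\eta$ so small that this and \eqref{theta} imply $\int\widetilde\theta_j(X)|\psi|^2\ge\frac12$ for all $1\le j\le n$. Summing over $j$, and using \eqref{upper} and \eqref{theta}, we arrive at
\[
\frac n2\le\sup_{b\in\T}\sum_{j=1}^n\widetilde\theta_j(b)\le\frac{12Kw}{\eta g}.
\]
This bound on $n$ is trivially true if $n=0$. Together with \eqref{nscales} and $w\ge c_2g$, it proves \eqref{plateau}.
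\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

\begin{proof}[\normalfont\bfseries Proof of Theorem~\ref{thm:general}]
Let $\Pi_\delta\ne0$ and $\eps_0=C_2\delta/g^2$. Suppose first that $\eps_0<1$. By Proposition~\ref{prop:ballistic}, $c_2g\le w(\eps)\le3K$ on $[\eps_0,1]$. Since $w$ is monotone, the sets
\[
I_i=\big\{\eps\in[\eps_0,1]:\ 3K(1+\eta)^{-i-1}<w(\eps)\le3K(1+\eta)^{-i}\big\},\qquad i=0,1,\cdots,
\]
are intervals. They cover $[\eps_0,1]$, and at most $C\log(2/g)$ of them are nonempty. Proposition~\ref{prop:peierls} applies to any two points of the same $I_i$, so
\[
\int_{I_i}\frac{d\eps}\eps\le\frac{C(1+\eta)^{-i}}g+C\log\frac2g .
\]
Summation yields $\log(1/\eps_0)\le C/g+C\log^2(2/g)\le C/g$. The final bound is obvious if $\eps_0\ge1$. Hence $\delta\ge e^{-C/g}$ with a larger $C$, which means that $\operatorname{dist}(\mu,\sigma(H))\ge e^{-C/g}$. Since $E_\pm\in\sigma(H)$ and $E_-\le\mu\le E_+$, the theorem follows.
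\end{proof}

\section{Applications to continuous and discrete models}\label{sec:appl}

We now verify (H1)--(H4) for the two families of models described in Section 1.

\subsection{Proof of Theorem~\ref{thm:nls}}

We treat tubes in any dimension, since the argument is the same.

\begin{proposition}\label{prop:tube}
Let $d\ge1$, $K_0\ge1$, $1<p\le2$ and $p<1+2/d$. Let $\Omega\subset\R^d$ be open with $|\{x\in\Omega:a\le x_1\le a+1\}|\le K_0$ for all $a\in\R$, and let $V_0$ be real with $\|V_0\|_\infty\le K_0$. Suppose that $u_1,\cdots,u_N$ minimize
\[
\int_\Omega\Big(\sum_{j=1}^N|\nabla u_j|^2+V_0\rho-\frac1p\rho^p\Big)dx
\]
among real orthonormal systems in $H_0^1(\Omega)$. Let $P$ be the projection onto their span, and let $H=-\nabla^2+V_0-\rho^{p-1}$ with Dirichlet conditions. If $E_-\le K_0$, then $\|\rho\|_\infty\le C$ and $E_+-E_-\ge c$, where $c,C>0$ depend only on $d$, $p$ and $K_0$.
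\end{proposition}

\begin{proof}
By the Euler--Lagrange equations, we may take the $u_j$ to be eigenfunctions of $H$. The Sobolev embedding gives $\rho^{p-1}\in L^r$ for some $r>\max\{1,d/2\}$, so these eigenfunctions are bounded \cite{Sim}. Thus $\bar\rho:=\|\rho\|_\infty<\infty$. Comparison with the free heat kernel shows that for all $t>0$,
\[
\rho(x)\le e^{tE_-}e^{-tH}(x,x)\le(4\pi t)^{-d/2}e^{t(2K_0+\bar\rho^{\,p-1})}.
\]
Optimizing in $t$ gives $\bar\rho\le C(2K_0+\bar\rho^{\,p-1})^{d/2}$. Since $d(p-1)/2<1$, we get $\bar\rho\le C$.

Take $\T=\R$, $X=x_1$ and $B=-2i\partial_1$. Then (H1) and (H2) are clear. Moreover,
\[
[H,f(X)]+if'(X)B=-f''(X),\qquad
\|\partial_1\varphi\|^2\le\langle\varphi,(H-E_-)\varphi\rangle+(2K_0+\bar\rho^{\,p-1})\|\varphi\|^2,
\]
which gives (H3). Finally, let $Q$ be as in (H4), and put $\tau=\rho_{Q-P}\ge-\rho$. An orthonormal basis of $\Ran Q$ is an admissible competitor. By minimality and Taylor's formula,
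\[
\Tr H(Q-P)\ge\int_\Omega\Big(\frac{(\rho+\tau)^p-\rho^p}p-\rho^{p-1}\tau\Big)
\ge\frac{p-1}2\int_\Omega\tau^2(\bar\rho+|\tau|)^{p-2}\ge\frac{p-1}{2(1+\bar\rho)}\int_\Omega\Phi(\tau).
\]
So (H4) holds, and Theorem~\ref{thm:general} applies.
\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Theorem~\ref{thm:nls}]
Here $\Omega=\R$, $V_0=0$, $E_-=\mu_N$ and $E_+=\mu_{N+1}$. Proposition~\ref{prop:tube} with $K_0=\max\{1,\mu_N\}$ shows that $\mu_N<\mu_{N+1}$. Since $\rho$ vanishes at infinity, the essential spectrum of $H$ is $[0,\infty)$, and so $\mu_{N+1}\le0$. Hence $\mu_N<0$ and $K_0=1$. The resulting gap depends only on $p$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:holstein}}

\begin{proof}[\normalfont\bfseries Proof of Theorem~\ref{thm:holstein}]
Put $H=T-V$, and let $P$ project onto real eigenvectors for $\lambda_1,\cdots,\lambda_N$. For every field $V'$ and every projection $Q$ of rank $N$,
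\[
\Tr(T-V')Q+\frac1{4g}\|V'\|_2^2\ge\mathcal H(V')\ge\mathcal H(V)=\Tr(T-V)P+\frac1{4g}\|V\|_2^2 .
\]
Taking $Q=P$ shows that $V=2g\rho_P$. Taking $V'=2g\rho_Q$ then gives $\Tr H(Q-P)\ge g\|\rho_Q-\rho_P\|_2^2$. Thus (H4) holds with the constant $g_*$.

Choose real numbers $s_{xy}=-s_{yx}$ with $X(y)=X(x)+s_{xy}$ and $|s_{xy}|=\operatorname{dist}(X(x),X(y))$, and set $B_{xy}=it_{xy}s_{xy}$. The matrix $[H,f(X)]+if'(X)B$ has entries
\[
t_{xy}\big[f(X(y))-f(X(x))-s_{xy}f'(X(x))\big].
\]
By Taylor's formula, the Schur test and \eqref{hop}, its norm is at most $K\|f''\|_\infty$, and also $\|B\|\le K$. So (H1)--(H3) hold, and Theorem~\ref{thm:general} gives (i).

For (ii) we use the twist of Lieb, Schultz and Mattis \cite{LSM}. Let $\Theta=e^{2\pi iX/\Lambda}$, so that $\|[H,\Theta]\|\le C/\Lambda$ by (H3). We have
\[
(1-P)\Theta P=\int_0^\infty e^{-tH}(1-P)[H,\Theta]Pe^{tH}dt,
\qquad\hbox{hence}\qquad
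\|(1-P)\Theta P\|\le\frac C{\Lambda(E_+-E_-)} .
\]
By (i), this norm is less than one if $\Lambda\ge e^{C/g_*}$ with $C$ large enough. Then $P\Theta P$ is invertible on $\Ran P$. The translation by $r$ commutes with $H$, and hence with $P$ because of the gap. Its eigenvalues are $(\Lambda/r)$-th roots of unity, and $P\Theta P$ permutes the corresponding eigenspaces in $\Ran P$ cyclically. These $\Lambda/r$ spaces thus have equal dimensions, so $\Lambda/r$ divides $N$.
\end{proof}

\section{The structure of minimizers for large $N$}\label{sec:structure}

This section is devoted to Theorem~\ref{thm:structure}. We fix $1<p<2$, write $J_N=J_N(p)$ and $e=e(p)$, and let $c,C$ depend only on $p$. We need three facts from \cite[Lemma 12, Theorems 14 and 4]{GLN}:
\begin{itemize}
\item $J_{k+l}\le J_k+J_l$ for all $k,l\ge1$;
\item $J_N$ is attained if $J_N<J_k+J_{N-k}$ for all $1\le k<N$;
\item $J_N$ is attained for infinitely many $N$.
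\end{itemize}
They are stated there for complex-valued functions. They hold for \eqref{JN} as well, since minimizers are spanned by simple eigenfunctions of a real operator; see also \cite[Section 7]{CGLW}. By induction, the first two facts show that every $J_N$ can be written as
\begin{equation}\label{pieces}
J_N=J_{n_1}+\cdots+J_{n_k},\qquad n_1+\cdots+n_k=N,\qquad\hbox{each }J_{n_i}\hbox{ attained}.
\end{equation}

Let $U$ be a minimizer solving \eqref{sys}, let $V=\rho^{p-1}$, and let $P$ be the projection onto the span of the $u_j$. Proposition~\ref{prop:tube} and Theorem~\ref{thm:nls} give
\begin{equation}\label{basic}
\rho\le C,\qquad-\|V\|_\infty\le\mu_j\le\mu_N\le-\Delta,\qquad\sigma(H)\cap(\mu_N,\mu_N+\Delta)=\emptyset .
\end{equation}
The function $|U'|^2+\sum_j\mu_ju_j^2+\rho^p/p$ is constant by \eqref{sys}, and integrable, so it vanishes. Hence $|U'|^2\le C\rho$. Differentiating $\rho$, we obtain
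\begin{equation}\label{rho}
|\rho'|\le C\rho,\qquad \rho''\ge2(|\mu_N|-V)\rho .
\end{equation}
In particular $\rho>0$. If $V\le\Delta/2$ on $[x,\infty)$, then $\rho''\ge\Delta\rho$ there, and the maximum principle gives
\begin{equation}\label{tail}
\rho(y)\le\rho(x)e^{-\sqrt\Delta\,(y-x)}\qquad\hbox{for }y\ge x .
\end{equation}
The same holds near $-\infty$.

\subsection{Localized orbitals}

Following Kivelson \cite{Kiv} and Nenciu--Nenciu \cite{NN}, we diagonalize the position operator on $\Ran P$. Let $\phi_1,\cdots,\phi_N$ be a real orthonormal basis of $\Ran P$ with $Px\phi_j=z_j\phi_j$ and $z_1\le\cdots\le z_N$.

\begin{lemma}\label{lem:wannier}
There exists $\alpha=\alpha(p)>0$ such that $|\phi_j(x)|\le Ce^{-\alpha|x-z_j|}$. Moreover, $\rho(z_j)\ge c$, and an interval of length one contains at most $C$ of the $z_j$. If $\{1,\cdots,N\}$ is cut after the indices $k_1<\cdots<k_m$ into blocks of sizes $n_0,\cdots,n_m$, then
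\begin{equation}\label{cut}
\sum_{i=0}^mJ_{n_i}\le J_N+C\sum_{i=1}^me^{-\alpha(z_{k_i+1}-z_{k_i})}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:CT}, the kernel of $P$ satisfies $|P(x,y)|\le Ce^{-2\alpha|x-y|}$, and we may assume $2\alpha\le\sqrt\Delta$. Then $M:=\sup_xe^{\alpha|x-z_j|}|\phi_j(x)|$ is finite by \eqref{tail}. From $P\phi_j=\phi_j$ and $Px\phi_j=z_j\phi_j$ we get
\[
(x-z_j)\phi_j(x)=\int_\R(x-y)P(x,y)\phi_j(y)\,dy .
\]
Hence $|x-z_j|e^{\alpha|x-z_j|}|\phi_j(x)|\le C_*M$ for some $C_*=C_*(p)$. So the supremum defining $M$ can be restricted to $|x-z_j|\le2C_*$, where $|\phi_j|\le\sqrt\rho\le C$. This gives $M\le C$.

Each $\phi_j$ now has half of its mass within distance $C$ of $z_j$. The bound $\rho(z_j)\ge c$ follows from this and \eqref{rho}. The bound on the number of centers in a unit interval follows from $\sum_j\phi_j^2=\rho\le C$.

Let $\rho_i$ be the density of the $i$-th block of the $\phi_j$, and put $\rho_{<i}=\rho_0+\cdots+\rho_{i-1}$. We use the blocks as trial states. Their kinetic energies add up to that of $U$, so
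\[
\sum_{i=0}^mJ_{n_i}-J_N\le\frac1p\sum_{i=1}^m\int_\R\big[(\rho_{<i}+\rho_i)^p-\rho_{<i}^p-\rho_i^p\big]\le C\sum_{i=1}^m\int_\R\min\{\rho_{<i},\rho_i\}.
\]
By the first part of the proof, $\rho_{<i}(x)\le Ce^{-2\alpha(x-z_{k_i})}$ for $x\ge z_{k_i}$, and $\rho_i(x)\le Ce^{-2\alpha(z_{k_i+1}-x)}$ for $x\le z_{k_i+1}$. Splitting each integral at the midpoint of $z_{k_i}$ and $z_{k_i+1}$ gives \eqref{cut}.
\end{proof}

\subsection{A uniform binding estimate}

It is shown in \cite{GLN} that two distant copies of a minimizer attract each other. We need a version of this which is uniform in $N$. For this purpose we choose the distance so that the tail of $\rho$ has an almost constant decay rate on the relevant range.

\begin{lemma}\label{lem:mirror}
If $J_N$ is attained, then $J_{2N}\le2J_N-c$.
\end{lemma}

\begin{proof}
By \eqref{basic}, $\max V\ge\Delta$. After a translation we may assume that $V(0)=\Delta/2$ and $V\le\Delta/2$ on $[0,\infty)$. Then $\rho(0)$ depends only on $p$. By \eqref{rho} and \eqref{tail},
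\[
\lambda(x):=\frac1x\log\frac{\rho(0)}{\rho(x)}\in[\sqrt\Delta,C_0]\qquad\hbox{for }x>0,
\]
with $C_0=C_0(p)$. Fix $\vartheta\in(0,1)$ with $2(1-\vartheta)^2>p$, and an integer $k\ge1$ with $(1-\vartheta)^kC_0<\sqrt\Delta$.

\medskip\noindent\textbf{Step 1. Choice of the distance.}
We claim that for any $R\ge1$ there exists $b\in[R,(2/\vartheta)^kR]$ such that
\begin{equation}\label{rate}
\lambda(x)\ge(1-\vartheta)\lambda(b)\qquad\hbox{for all }x\in[\vartheta b,2b].
\end{equation}
Indeed, start from $b=\vartheta^{-k}R$. Whenever \eqref{rate} fails, replace $b$ by a point $x$ where it fails. Each replacement multiplies $\lambda(b)$ by a factor less than $1-\vartheta$, so fewer than $k$ replacements can occur. This proves the claim.

\medskip\noindent\textbf{Step 2. Overlap and attraction.}
Put $\lambda=\lambda(b)$ and $\widetilde\rho(x)=\rho(2b-x)$. For $\vartheta b\le x\le b$, \eqref{rate} gives $\rho\widetilde\rho\le Ce^{-2(1-\vartheta)\lambda b}$. For $x\le\vartheta b$, we use $\rho\le C$, \eqref{tail}, and \eqref{rate} at the point $(2-\vartheta)b$. This gives
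\[
\rho\widetilde\rho\le Ce^{-(1-\vartheta)(2-\vartheta)\lambda b}\,e^{-\sqrt\Delta\,(\vartheta b-x)}.
\]
By symmetry about $b$,
\[
s:=\int_\R\sqrt{\rho\widetilde\rho}\,dx\le Cb\,e^{-(1-\vartheta)^2\lambda b}.
\]
On $[b-1,b+1]$, both $\rho$ and $\widetilde\rho$ are at least $c\rho(b)$ by \eqref{rho}. Therefore
\[
\int_\R\big[(\rho+\widetilde\rho)^p-\rho^p-\widetilde\rho^{\,p}\big]\ge(2^p-2)\int_\R\min\{\rho,\widetilde\rho\}^p\ge c\,e^{-p\lambda b}.
\]
If $R$ is large, then $s\le\frac12$, and Lemma~\ref{lem:ortho} yields
\[
J_{2N}\le2J_N-c\,e^{-p\lambda b}+Cb^2e^{-2(1-\vartheta)^2\lambda b}.
\]
Since $2(1-\vartheta)^2>p$ and $\lambda\ge\sqrt\Delta$, we can fix $R=R(p)$ so that the last term is at most half of $ce^{-p\lambda b}$. As $\lambda b\le C_0(2/\vartheta)^kR$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:structure}}

\begin{proof}[\normalfont\bfseries Proof of Theorem~\ref{thm:structure}]
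We proceed in four steps.

\medskip\noindent\textbf{Step 1. Proof of \eqref{surface}.}
If $J_N$ is attained, then $2Ne\le J_{2N}\le2J_N-c$ by Lemma~\ref{lem:mirror}. In view of \eqref{pieces}, there exists $c_0=c_0(p)>0$ with $J_N\ge Ne+c_0$ for all $N$. For the upper bound, fix $n$. Take $N=mn+r$ with $1\le r\le n$ such that $J_N$ is attained. By \eqref{cut}, $mJ_n+J_r\le J_N+Cm$. Dividing by $m$ and letting $N\to\infty$ through such values gives $J_n\le ne+C$.

\medskip\noindent\textbf{Step 2. Proof of (i) and (ii).}
In view of Lemma~\ref{lem:wannier}, only the number of large spacings remains to be bounded. Suppose that $z_{j+1}-z_j>R$ for $m$ indices $j$, and cut at all of them. Then \eqref{cut} and \eqref{surface} give
\[
Ne+(m+1)c_0\le Ne+C+Cme^{-\alpha R}.
\]
Fixing $R$ with $Ce^{-\alpha R}\le c_0/2$, we obtain $m\le C$.

\medskip\noindent\textbf{Step 3. Proof of (iii).}
Let $I$ be an interval with center $y$ and length $L_0$, where $L_0=L_0(p)$ is large. If $\max_IV-\min_IV>\Delta/4$, then $\max_I\rho\ge(1+c)\min_I\rho$, because $V\le C$.

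Assume instead that $\max_IV-\min_IV\le\Delta/4$. The number $\mu_*=\mu_N+\Delta/2$ is at distance at least $\Delta/2$ from $\sigma(H)$. We claim that $V+\mu_*<0$ on $I$. Otherwise $k^2:=V(x_0)+\mu_*\ge0$ for some $x_0\in I$, and $\varphi(x)=\zeta_{L_0}(x-y)e^{ikx}$ satisfies
\[
\|(H-\mu_*)\varphi\|\le(\Delta/4+C/L_0)\|\varphi\|<\tfrac12\Delta\|\varphi\|,
\]
which is impossible. The claim and \eqref{rho} give $\rho''\ge\Delta\rho$ on $I$. Hence
\[
\max_I\rho\ge\cosh(\sqrt\Delta\,L_0/2)\,\rho(y)\ge2\min_I\rho .
\]
This proves the first assertion of (iii).

Suppose now that $\rho$ has no local maximum within distance $mL_0$ of $z_j$. Then on one side of $z_j$ it increases away from $z_j$ over the length $mL_0$. The first assertion gives $(1+c)^m\rho(z_j)\le\|\rho\|_\infty$, and so $m\le C$ by Lemma~\ref{lem:wannier}. The lower bound on the number of local maxima then follows from (ii).

\medskip\noindent\textbf{Step 4. Proof of (iv).}
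Precompactness follows from \eqref{basic} and \eqref{rho}. By \eqref{rho}, a limit is either zero or positive, and in the second case it is nonconstant by (iii). Along the subsequence, the translated operators $H$ converge in the strong resolvent sense. So the gap in \eqref{basic} passes to the limit. Finally, by (ii) there is a run of at least $cN$ consecutive centers with spacings at most $C$, and for large $N$ it spans an interval of length at least $cN$. On this interval $\rho\ge c$, by \eqref{rho} and $\rho(z_j)\ge c$. We take $y_N$ to be its midpoint.
\end{proof}

\appendix
\section{Auxiliary estimates}\label{app}

We keep the notation of Section~\ref{sec:structure}. The first lemma is the estimate of Combes and Thomas \cite{CT}. We recall its proof to show that the constants do not depend on $N$.

\begin{lemma}\label{lem:CT}
There exists $\alpha=\alpha(p)>0$ such that $|P(x,y)|\le Ce^{-2\alpha|x-y|}$.
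\end{lemma}

\begin{proof}
By \eqref{basic}, there is a contour of length at most $C$ which surrounds $\mu_1,\cdots,\mu_N$ and no other spectrum, and which stays at distance at least $\Delta/2$ from $\sigma(H)$. On this contour, $(H-z)^{-1}:L^2\to H^1$ has norm at most $C$. By a Neumann series, the same is true for $H_a=H+2a\partial_x-a^2$ if $a\in\mathbb C$, $|a|\le3\alpha$ and $\alpha$ is small.

The Riesz projection of $H_a$ is analytic in $a$. It has the kernel $e^{a(x-y)}P(x,y)$ for imaginary $a$, and hence for all these $a$. Since it maps $L^2$ into $L^\infty$ with norm at most $C$,
\[
\sup_x\int_\R|P(x,y)|^2e^{\pm4\alpha(x-y)}dy\le C .
\]
The lemma follows from $P(x,y)=\int P(x,t)P(t,y)\,dt$ and the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:ortho}
Let $b\in\R$, $\widetilde\rho(x)=\rho(2b-x)$, and assume that $s:=\int_\R\sqrt{\rho\widetilde\rho}\le\frac12$. Then
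\[
J_{2N}\le2J_N-\frac1p\int_\R\big[(\rho+\widetilde\rho)^p-\rho^p-\widetilde\rho^{\,p}\big]dx+Cs^2 .
\]
\end{lemma}

\begin{proof}
Put $\widetilde u_j(x)=u_j(2b-x)$, $\mathcal U=(u_1,\cdots,u_N,\widetilde u_1,\cdots,\widetilde u_N)^\top$ and $V_1=(\rho+\widetilde\rho)^{p-1}$. The Gram matrix of $\mathcal U$ is $G=I+S$, where $S$ has only off-diagonal blocks, given by $S_0=(\langle u_i,\widetilde u_j\rangle)_{i,j}$ and its transpose. By Minkowski's inequality, $\|S_0\|_\HS\le s$. In particular $\|G^{-1}\|\le2$.

Let $h$ be the matrix of $-\partial_x^2-V_1$ in the family $\mathcal U$. By \eqref{sys} and \eqref{basic}, its operator norm is at most $C$. Its off-diagonal block has the entries $\int(\mu_i+V-V_1)u_i\widetilde u_j$, so this block has Hilbert--Schmidt norm at most $Cs$.

The family $G^{-1/2}\mathcal U$ is orthonormal, with density $\mathcal U^\top G^{-1}\mathcal U$. The convexity of $t\mapsto t^p$ gives
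\[
J_{2N}\le E_p(G^{-1/2}\mathcal U)\le E_p(\mathcal U)+\operatorname{tr}\big[(G^{-1}-I)h\big].
\]
Since $G^{-1}-I=-S+SG^{-1}S$, the trace is at most $Cs^2$. Finally,
\[
E_p(\mathcal U)=2J_N-\frac1p\int_\R\big[(\rho+\widetilde\rho)^p-\rho^p-\widetilde\rho^{\,p}\big]dx,
\]
which completes the proof.
\end{proof}

\end{document}
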